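\documentclass[12pt, reqno]{amsart}
\usepackage[a4paper, centering]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\La}{\Lambda}\nc{\Z}{\mathbb{Z}}\nc{\Qlb}{\overline{\mathbb{Q}}_\ell}
\nc{\Bun}{\mathrm{Bun}}\nc{\Sht}{\mathrm{Sht}}\nc{\Hk}{\mathrm{Hk}}\nc{\Hck}{\mathrm{Hck}}
\nc{\Par}{\mathrm{Par}}\nc{\St}{\mathrm{St}}\nc{\Shv}{\mathrm{Shv}}
\nc{\Coh}{\mathrm{Coh}}\nc{\IndCoh}{\mathrm{IndCoh}}\nc{\QCoh}{\mathrm{QCoh}}
\nc{\Perf}{\mathrm{Perf}}\nc{\Vect}{\mathrm{Vect}}\nc{\Rep}{\on{Rep}}
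\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}\nc{\cInd}{\on{c-Ind}}
\nc{\Spd}{\on{Spd}}\nc{\Spa}{\on{Spa}}\nc{\Spec}{\on{Spec}}
\nc{\Ch}{\mathrm{Ch}}\nc{\Nt}{\mathrm{Nt}}\nc{\CT}{\mathrm{CT}}\nc{\rot}{\mathrm{rot}}
\nc{\Fr}{\mathrm{Fr}}\nc{\tame}{\mathrm{tame}}\nc{\sch}{\mathrm{sch}}
\nc{\red}{\mathrm{red}}\nc{\Red}{\mathrm{Red}}\nc{\mer}{\mathrm{mer}}\nc{\op}{\mathrm{op}}
\nc{\frakB}{\mathfrak{B}}\nc{\sT}{\mathsf{T}}\nc{\sC}{\mathsf{C}}\nc{\bfQ}{\mathbf{Q}}
\nc{\calA}{\mathcal{A}}\nc{\calD}{\mathcal{D}}\nc{\calE}{\mathcal{E}}\nc{\calF}{\mathcal{F}}
\nc{\calH}{\mathcal{H}}\nc{\calI}{\mathcal{I}}\nc{\calM}{\mathcal{M}}\nc{\calO}{\mathcal{O}}
\nc{\calP}{\mathcal{P}}\nc{\calQ}{\mathcal{Q}}\nc{\calR}{\mathcal{R}}\nc{\calS}{\mathcal{S}}
\nc{\calU}{\mathcal{U}}\nc{\calW}{\mathcal{W}}\nc{\calY}{\mathcal{Y}}\nc{\calZ}{\mathcal{Z}}
\nc{\hG}{\hat{G}}\nc{\hT}{\hat{T}}\nc{\hB}{\hat{B}}\nc{\git}{/\!\!/}

\begin{document}

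\title{The Fargues--Scholze conjecture in depth zero.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the depth-zero part of the categorical local Langlands conjecture of Fargues and Scholze, with $\Qlb$-coefficients, for every unramified $p$-adic group and every pair of primes $\ell\neq p$.
Two further theorems go into the proof.
The first identifies Zhu's category of $\Qlb$-sheaves on the stack of isocrystals with the category of lisse sheaves on $\Bun_G$; this was known only for torsion coefficients.
The second shows that, under this identification, Hecke operators are given by convolution with central sheaves.
Both rest on a henselian property of spatial kimberlites.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The local Langlands correspondence was first realized geometrically in the cohomology of the Lubin--Tate and Drinfeld towers.
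Fargues and Scholze \cite{FS} organized this cohomology, together with that of all moduli spaces of $p$-adic shtukas, into a single structure.
This is the spectral action of perfect complexes on the stack $\Par$ of $L$-parameters on the category
\[\calD=\calD_{\mathrm{lis}}(\Bun_G,\Qlb).\]
They conjecture that by acting on one object, the Whittaker sheaf, one identifies $\calD$ with $\IndCoh(\Par)$.
This is known for tori \cite{Zou} and over certain loci of sufficiently generic parameters.
For $\mathrm{GL}_n$, Hansen and Mann \cite{HM} reduce it to a compatibility with Eisenstein series.
Their approach takes a classical local Langlands correspondence as input.

\subsection{Why compare the two local Langlands categories?}
Zhu \cite{Zhu} attaches to $G$ a second category $\Shv(\frakB)$, made of sheaves on the stack $\frakB$ of $G$-isocrystals.
For unramified $G$ he identifies its depth-zero part with $\IndCoh(\Par^\tame)$, by taking the trace of Frobenius on Bezrukavnikov's equivalence.
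Hecke operators on the Fargues--Fontaine curve play no role in his construction, so his theorem by itself says nothing about the conjecture of Fargues and Scholze.

Gleason introduced spatial kimberlites in \cite{Gle26} to connect the two theories through the stack of shtukas.
With this tool, Gleason, Hamann, Ivanov, Louren\c{c}o and Zou \cite{GHILZ} proved that the two categories are equivalent for torsion coefficients.
Two obstacles then remain.
First, Zhu's equivalence is a theorem about $\Qlb$-coefficients, and $\calD$ is not recovered from its torsion analogues by a limit.
Second, one has to relate the two spectral actions.
This is the linearity conjecture of \cite{GHILZ}.
In this article we remove the first obstacle, and we prove enough about the second to settle the conjecture of Fargues and Scholze in depth zero.

\subsection{The main results.}
Let $E$ be a finite extension of $\mathbb{Q}_p$ with residue field $\mathbb{F}_q$.
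Let $\La=\Qlb$ with $\ell\neq p$, and fix $\sqrt q\in\La$.
Let $G$ be a quasi-split reductive group over $E$ with a Whittaker datum $(U,\psi)$.
Let $\calW_\psi\in\calD$ be the extension by zero of $\cInd_{U(E)}^{G(E)}\psi$, and let
\[c_\psi:\calD\to\QCoh(\Par)\]
be the right adjoint of $P\mapsto P*\calW_\psi$.
Conjecture X.1.4 of \cite{FS} says that $c_\psi$ identifies the compact objects of $\calD$ with the bounded coherent complexes of quasicompact support.
Let $\calD^0\subseteq\calD$ consist of the sheaves whose restriction to every stratum $\Bun_G^b$ has depth zero.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:A}
Suppose that $G$ is unramified.
Then $\calD^0$ is stable under the spectral action, and $c_\psi$ restricts to a $\Perf(\Par)$-linear equivalence
\[c_\psi:\calD^{0,\omega}\xrightarrow{\ \simeq\ }\Coh(\Par^\tame).\]
It takes the depth-zero summand $\calW^0_\psi$ of $\calW_\psi$ to the structure sheaf.
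\end{theorem}

There is no condition on $p$, on the center, or on the Dynkin type.
The theorem shows in particular that excursion operators give an isomorphism $\calO(\Par^\tame)\simeq\End(\calW_\psi^0)$.
It also gives a nonzero Hecke eigensheaf for every tame $L$-parameter, semisimple or not, by transport of the direct image of $\La$ along the corresponding point of $\Par^\tame$.

The geometric input is the following.

\begin{theorem}[Theorems \ref{thm:comparison} and \ref{thm:hecke}]\label{thm:B}
The following statements hold.
\begin{enumerate}
\item For quasi-split $G$ there is an equivalence $\Phi:\Shv(\frakB,\Qlb)\simeq\calD$, in all depths, which is compatible with restriction to the Newton strata.
\item Suppose that $G$ is unramified.
Let $\Ch$ be affine Deligne--Lusztig induction from the monodromic affine Hecke category, and let $\calZ_V$ be the central sheaf obtained from $V\in\Rep\hG$ by $p$-adic nearby cycles.
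There are isomorphisms
\[T_V\,\Phi\,\Ch(F)\simeq\Phi\,\Ch(\calZ_V\star F),\]
compatible with tensor products in $V$ and with the action of the Weil group.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $\mathbb{L}$ be Zhu's equivalence.
We show that $\mathbb{L}\circ\Phi^{-1}\simeq\alpha\circ c_\psi$ on $\calD^{0,\omega}$, for a $t$-exact autoequivalence $\alpha$ of $\Coh(\Par^\tame)$.
Thus the $\Qlb$-version of the linearity conjecture holds once $\mathbb{L}$ is renormalized by $\alpha$.
We do not prove that $\alpha$ is trivial; it depends on how Bezrukavnikov's equivalence is normalized.
We also do not compare $\Phi$ with the torsion functor of \cite{GHILZ}, and we do not prove that every sheaf with tame parameter has depth zero.
\end{remark}

\subsection{The methods.}
As in \cite{GHILZ}, the functor $\Phi$ comes from the special Newton polygon map $\sigma:\Sht\to\Bun_G$, and it is shown to be an equivalence by matching two semiorthogonal decompositions.
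With $\Qlb$-coefficients, however, excision fails and $\sigma_!$ is hard to control.
We work instead with the complexes $\Hom(\sigma^*B,N)$, where $B\in\calD^\omega$ and $N$ is an $\ell$-adic sheaf on a stack of shtukas.
In \S\ref{sec:hensel} we use spatial kimberlites to show that these complexes can be computed on the reduced locus.
This is a lisse counterpart of \cite[Theorem 6.2]{Gle26} and \cite[Lemma 4.3]{GL}, and it gives Theorem \ref{thm:B}.(1).

Applied to shtukas with an extra leg moving over $\Spd O_C$, the same result produces the map in Theorem \ref{thm:B}.(2).
This map is invertible for a formal reason, namely that $\Rep\hG$ is rigid.
That use of duality goes back to Xue \cite{Xue} and Salmon \cite{Sal}.
The closest earlier work is by Fu \cite{Fu} who, following Eteve, uses the same degeneration to compute the inertial part of depth-zero parameters.
Fu assumes a smoothness property of stacks of shtukas and a twisted form of hyperbolic localization, and reports that Gleason, Yang and Zhu will prove versions of both.
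We do not need the first, and we prove what we need of the second in \S\ref{sec:central}, by the method of \cite{AGLR} and \cite{ALWY}.

One problem is left.
For $p$-adic groups, Bezrukavnikov's equivalence is imported from equal characteristic \cite{YZ}, so it has no built-in relation to $p$-adic nearby cycles.
In \S\ref{sec:rigid} we show that these nearby cycles define a monoidal endofunctor of the category of vector bundles on a completion of $\hG/\hG$.
A valuation argument along the discriminant shows that it is an equivalence.
This is the source of $\alpha$.

\section{Notation and recollections}

We fix a uniformizer $\pi\in E$, we let $k=\overline{\mathbb{F}}_q$, and we work over $\ast=\Spd k$.
Let $C$ be a completed algebraic closure of $E$ and let $z=\pi^\flat\in C^\flat$.
Put $S=\Spd O_C$, with generic point $\eta=\Spd C$ and closed point $s$.
Let $\calI$ be an Iwahori model of $G$.
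Let $I=L^+\calI$, with pro-unipotent radical $I^u$ and quotient torus $\sT$.

For a perfect scheme $X$, the v-sheaves $X^\diamond$ and $X^\diamondsuit$ are those of $R^+$-points and of $R$-points, and $c^*$ denotes analytification of sheaves \cite[\S27]{Sch}.
For kimberlites we use the notation $X^\red$, $X^\Red$, $X^{\mathrm{an}}$ and $\widehat X_{/Z}$ of \cite{Gle26}.

All functors are derived.
We regard solid and lisse sheaves as v-sheaves of modules over the condensed ring $\La$, and $f_\natural$ is the left adjoint of $f^*$ on solid sheaves.
\emph{Throughout, $B$ denotes an object of $\calD^\omega$ and $M$ a bounded complex of $\La$-vector spaces.}

\subsection{The analytic category.}
Let $j_b:\Bun_G^b\to\Bun_G$ be a stratum and let $\Bun_G^{\le b}$ be the open substack of its generalizations.
Consider the chart
\[[\ast/G_b(E)]\xleftarrow{\gamma_b}\calM_b=[\widetilde{\calM}_b/G_b(E)]\xrightarrow{\sigma_b}\Bun_G\]
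of \cite[\S V.3]{FS}.
Its image is $\Bun_G^{\leq b}$.
The preimage of $\Bun_G^b$ is a closed point, the \emph{origin}, whose complement we denote by $\calM_b^\circ$.

\begin{theorem}[Fargues--Scholze]\label{thm:FS}
The following statements hold.
\begin{enumerate}
\item The functor $j_{b\sharp}=\sigma_{b\natural}\gamma_b^*$ is a fully faithful left adjoint of $j_b^*$.
Extension by zero $j_{b!}$ is the cone of the map to $j_{b\sharp}$ from its analogue for $\calM^\circ_b$.
The objects $j_{b!}\cInd_K^{G_b(E)}\La$, for $K$ open and pro-$p$, generate $\calD^\omega$ \cite[VII.7.2--VII.7.4]{FS}.
\item A lisse sheaf on $\widetilde{\calM}_b\times\eta$ that vanishes at the origin and on its complement is zero \cite[VII.6.7, proof of VII.7.3]{FS}.
\item The homology of $\Bun_G$ with coefficients in $A\otimes B$ is $\Hom(\mathbb{D}_{\mathrm{BZ}}B,A)$, for an anti-autoequivalence $\mathbb{D}_{\mathrm{BZ}}$ of $\calD^\omega$ \cite[VII.7.6]{FS}.
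\item For $V\in\Rep\hG^n$, let $\calS_V$ be the Verdier dual of the Satake sheaf and $\calS_V^\vee$ its solid dual.
Let $h_1,h_2$ be the projections of the global Hecke stack $\Hck$ over $\eta^n$.
Then $h_{2\natural}(h_1^*A\otimes\calS_V^\vee)$ is the pullback of an object $T_VA\in\calD$, and $T_V$ preserves $\calD^\omega$.
Under the spectral action, the bundle $V\otimes\calO$ with its universal Weil action acts by $T_V$ with its Weil action \cite[IX.2, X.1]{FS}.
\end{enumerate}
\end{theorem}

For $A\in\calD^\omega$ we put
\[\langle A\rangle(B,M)=\Hom_{\Bun_G}(A\otimes B,M).\]
By (3) and the Yoneda lemma, $A\mapsto\langle A\rangle$ is a fully faithful contravariant functor from $\calD^\omega$ to $\La$-bilinear functors of $(B,M)$.

Let $\frakB=LG/\mathrm{Ad}_\varphi LG$ and $\Sht^\sch=LG/\mathrm{Ad}_\varphi I$, with the ind-proper map $\Nt:\Sht^\sch\to\frakB$.
Let $i_b:\frakB_b\to\frakB$ be the Newton strata.
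Let $\Sht_0$ be the v-stack of $\calI$-shtukas on $\calY=\calY_{[0,\infty)}$ with one leg, at $\pi=0$.

\begin{theorem}[Gleason--Ivanov--Zillinger {\cite{GIZ}}]\label{thm:GIZ}
There is a correspondence
\[\frakB^\diamondsuit\xleftarrow{\gamma}\Bun_G^\mer\xrightarrow{\sigma}\Bun_G.\]
Its restriction to $\frakB_b^\diamondsuit$ is $(\calM_b,\gamma_b,\sigma_b)$, and its base change to $(\Sht^\sch)^\diamondsuit$ is $\Sht_0$.
For a perfect scheme $Z$, maps $Z^\diamond\to\Bun_G$ are the same as $G$-isocrystals on $Z$, taken v-locally.
\end{theorem}

\subsection{The schematic category.}
For an affine perfect scheme $X$, Zhu sets $\Shv(X)=\on{Ind}(D^b_c(X,\La)^\op)$.
For prestacks one takes the limit over affine schemes.
His functors $f^!$ and $f_*$ are the opposites of the usual $f^*$ and $f_!$.
We keep the usual notation for constructible sheaves, and write $F^\op$ for the corresponding object of $\Shv$.

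\begin{theorem}[{\cite[Theorems 1.1, 1.2 and \S3]{Zhu}}]\label{thm:Zhu1}
The following statements hold.
\begin{enumerate}
\item The closure $\frakB_{\le b}$ of $\frakB_b=[\ast/G_b(E)]$ is finitely presented in $\frakB$.
The category $\Shv(\frakB)$ is compactly generated and $i_b^!$ preserves compact objects.
The objects $i_{b!}\rho$, for compact $\rho$, generate $\Shv(\frakB)^\omega$, and so do the objects $i_{b*}\rho$.
\item For every $b$ there is an element $w$ of the Iwahori--Weyl group such that
\[\Sht^\sch_{\le w}\times_\frakB\frakB_b=\Sht^\sch_w=[\ast/I_b],\]
where $I_b\subseteq G_b(E)$ is an Iwahori subgroup.
\end{enumerate}
\end{theorem}

Now let $G$ be unramified.
Let $\calH^c\subseteq D^b_c(I^u\backslash LG/I^u)$ be the thick subcategory generated by the extensions by zero of finite-order Kummer local systems on Bruhat cells.
The monodromic Hecke category is $\calH=\on{Ind}(\calH^{c,\op})$.
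It is monoidal under convolution, with unit $\mathbf 1$, and has a Frobenius automorphism $\phi$.

For $F\in\calH^c$, we obtain a sheaf $[F]$ on $\Sht^\sch$ by pulling back to $LG/\mathrm{Ad}_\varphi I^u$ and taking the $!$-pushforward along this $\sT$-torsor.
Put $\Ch(F)=\Nt_*[F]^\op$ and extend to $\calH$ by colimits.
The partial Frobenius on two-step shtukas gives isomorphisms
\[\rot_{F,F'}:\Ch(F\star F')\simeq\Ch(F'\star\phi F).\]

Fix $\tau\in I_E$ lifting a topological generator of tame inertia.
This identifies Kummer local systems on $\sT$ with torsion points of $\hT$.
It also identifies $\Par^\tame$ with
\[\{(g,f)\in\hG^2\mid f\,\Fr(g)f^{-1}=g^q\}/\hG.\]
Let $\zeta$ be one of the finitely many points of $\hT\git W$ with $\Fr(\zeta)=\zeta^q$.
It cuts out an open and closed substack $\Par_\zeta\subseteq\Par^\tame$, and a monoidal summand $\calH_\zeta\subseteq\calH$.

Let $R_0$ be the completed local ring of $\hT\git W$ at $\zeta$.
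Let $\mathsf p:\mathsf Y\to\mathsf X$ be the base change of $\hB/\hB\to\hG/\hG$ to $\Spec R_0$.
Put $\St=\mathsf Y\times_{\mathsf X}\mathsf Y$, with diagonal $\Delta:\mathsf Y\to\St$.
Frobenius acts on these stacks by automorphisms $\phi$, and $\Par_\zeta$ is the stack of fixed points of $\phi$ on $\mathsf X$.
We write $r:\Par_\zeta\to\mathsf X$ for the projection.
Since $R_0$ is complete, local cohomology embeds $\Coh(\St)$ as a full monoidal subcategory of the category $\IndCoh_\zeta(\St)$ of sheaves supported over $\zeta$.

\begin{theorem}[{\cite[Theorem 1.6, \S4, \S5]{Zhu}; see also \cite{Bez,DT,YZ}}]\label{thm:Zhu2}
The following statements hold.
\begin{enumerate}
\item There is a $\phi$-equivariant monoidal equivalence $\calH_\zeta\simeq\IndCoh_\zeta(\St)$.
It identifies monodromy with the action of functions on $\hT$, and it takes the Wakimoto sheaf $J_\mu$ to $\Delta_*\calO(\pm\mu)$.
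\item The pair $(\Ch,\rot)$ identifies the sum of the traces $\on{Tr}(\calH_\zeta,\phi)$ with the category of $A\in\Shv(\frakB)$ such that every $i_b^!A$ has depth zero.
\item Passing to traces in (1) gives $\mathbb{L}:\on{Tr}(\calH_\zeta,\phi)\simeq\IndCoh(\Par_\zeta)$.
Here $\mathbb{L}\Ch$ is pullback along $\Par_\zeta\times_{\mathsf X}\mathsf Y\to\St$, $y\mapsto(y,\phi y)$, followed by pushforward to $\Par_\zeta$.
The isomorphism $\rot$ is induced by $(y_0,y_1)\mapsto(y_1,\phi y_0)$.
\item Given a pinning of $G$ and an associated generic character $\psi_1$ of the pro-$p$ Iwahori subgroup $I^u(\mathbb{F}_q)$, the equivalence can be chosen so that $\mathbb{L}$ takes $i_{1*}\cInd_{I^u(\mathbb{F}_q)}^{G(E)}\psi_1$ to $\calO_{\Par^\tame}$.
\end{enumerate}
\end{theorem}

We have twisted by the canonical bundles of $\mathsf X$ and $\mathsf Y$ so as to use $*$-pullbacks of coherent sheaves.
Recall that $\mu\mapsto J_\mu$ is multiplicative.
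For $\lambda$ in a fixed Weyl chamber, convolution with $J_\lambda$ is convolution with the $!$-extension of the constant perverse sheaf on $I^u\pi^\lambda I^u/I^u$.
Here and below, a sign $\pm$ depends only on conventions and will play no role.

\section{The henselian property for lisse sheaves}\label{sec:hensel}

\subsection{Adic sheaves.}
\begin{definition}
A sheaf on a v-stack is \emph{adic} if it lies in the thick subcategory generated by the sheaves $K\otimes_OM$.
Here $O$ is the ring of integers of a finite extension of $\mathbb{Q}_\ell$, and $K$ is an $\ell$-complete complex of $O$-modules such that $K/\ell$ is bounded, \'etale and overconvergent.
\end{definition}

Pushforward along a qcqs map commutes with limits and with uniformly bounded filtered colimits.
So an identity between qcqs pushforwards that holds for bounded overconvergent \'etale $\Z/\ell^n$-sheaves also holds for adic sheaves.
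We use this without further comment.
Tensor products and $!$-pushforwards of the complexes $K$ are formed modulo $\ell^n$.

We call a map $f$ \emph{acyclic} if, after any base change, $N\simeq f_*f^*N$ for all adic $N$ and all torsion $N$ as above.
The basic example is a qcqs map whose geometric fibers are nonempty annuli
\[\{a\le|z|\le b\}\subseteq\Spa(C',C'^+)\times\eta.\]
Indeed, such a fiber is a limit of ordinary annuli, indexed by the finite extensions of $k(\!(z)\!)$, and the transition maps multiply $H^1$ by the ramification index.
Passing to increasing unions, we see that $\eta\to\ast$ is acyclic.

For torsion sheaves the next lemma is a case of \cite[Lemma 4.3]{GL}.
We need the more precise argument of \cite[\S IV.5]{FS}.

\begin{lemma}\label{lem:H1}
Let $X=\Spd A$ be an affine formal v-sheaf.
If $N$ is adic, or torsion as above, then $R\Gamma(X,N)\simeq R\Gamma(X^\Red,N)$.
\end{lemma}
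\begin{proof}
We may compute on $X\times\eta$.
Let $f_1,\dots,f_n$ generate an ideal of definition and put $|f|=\max|f_i|$.
For rational numbers $0<a\le a'$, consider the qcqs open subsets
\[X_a=\{|f|\le|z|^a\},\qquad X_{[a,a']}=\{|z|^{a'}\le|f|\le|z|^a\}.\]
The maps $X_{[a,a']}\to X^{\mathrm{an}}$ are acyclic.
The Mayer--Vietoris sequence for $X_a=X_{a'}\cup X_{[a,a']}$ therefore gives $R\Gamma(X_a,N)\simeq R\Gamma(X_{a'},N)$.

The intersection of the $X_{a'}$ is $X^\Red\times\eta$.
By \cite[Proposition 14.9]{Sch} we get $R\Gamma(X_a,N)\simeq R\Gamma(X^\Red\times\eta,N)$ for torsion $N$.
Both spaces are qcqs, so the same holds for adic $N$.
Now take the limit as $a\to0$.
\end{proof}

\subsection{Kimberlites over $\Bun_G$.}
Let $\calP_b\to\Bun_G^b$ be the tautological $G_b(E)$-torsor.
Let $\calF_{b,K}$ be the extension by zero to $\Bun_G$ of the \'etale sheaf of free abelian groups $\Z[\calP_b/K]$.

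\begin{lemma}\label{lem:generators}
We have $j_{b!}\cInd_K^{G_b(E)}\La\simeq\calF_{b,K}\otimes_\Z\La$.
\end{lemma}
\begin{proof}
The open immersion $u:\widetilde{\calM}_b^\circ\to\widetilde{\calM}_b$ is partially proper, so $u_\natural\La=u_!\Z\otimes\La$.
Hence the pullback of the right side to $\widetilde{\calM}_b$ is a sum of copies of the cone of $u_\natural\La\to\La$.
In particular this pullback is lisse, and the right side is solid.

The pullback of $\calF_{b,K}$ to $[\widetilde{\calM}_b/K]$ has a tautological section, and it vanishes away from the origin.
By adjunction we get a map from the left side to the right side.
Its cone vanishes on $\Bun_G^b$ and on $\Bun_G^{<b}$, and it becomes lisse on $\widetilde{\calM}_b\times\eta$.
It vanishes on $\Bun_G^{\le b}$ by Theorem \ref{thm:FS}.(2), and both sides are extended by zero from there.
\end{proof}

Let $X$ be a spatial kimberlite with a map $g:X\to\Bun_G$.
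Then $X^\red$ carries a $G$-isocrystal, and we have constructible closed subsets $Z_{<b}\subseteq Z_{\le b}\subseteq X^\red$.
A map $\Spd O_{C'}\to\Bun_G$ sends both points to the same stratum (see \cite[Theorem 13.2.1]{SW} and \cite[\S7]{Gle26}).
Consequently
\begin{equation}\label{eq:tubes}
g^{-1}(\Bun_G^{\le b})=\widehat X_{/Z_{\le b}},\qquad g^{-1}(\Bun_G^{<b})=\widehat X_{/Z_{<b}}.
\end{equation}

\begin{theorem}\label{thm:hensel}
If $N$ is an adic sheaf on $X$, then
\[\Hom_X(g^*B,N)\simeq\Hom_{X^\Red}(g^*B,N).\]
\end{theorem}
\begin{proof}
Spatial kimberlites are stable under finite limits \cite[Proposition 4.16]{Gle26}.
Each has a qcqs formally adic v-cover by some $\Spd A$, where $A$ is a product of valuation rings with algebraically closed fraction fields \cite[Lemma 4.8 and its proof]{Gle26}.
So $X$ has a formally adic hypercover by such v-sheaves, and this restricts to a hypercover of $X^\Red$.
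We may therefore assume that $X=\Spd A$.
By Lemma \ref{lem:generators} we may also assume that $B=\calF_{b,K}\otimes\La$.

We claim that $\calP_b$ is trivial on $g^{-1}(\Bun_G^b)$.
Put $Z_b=Z_{\le b}\setminus Z_{<b}$.
This scheme is qcqs and its connected components are spectra of strictly henselian valuation rings.
Hence its \'etale covers split, and $\calP_b$ has a section over $Z_b^\diamond$.

Let $K'\subseteq K$ be open, and apply Lemma \ref{lem:H1} Zariski locally on $Z_b$.
The induced section of $\mathbb{F}_\ell[\calP_b/K']$ extends uniquely to $\widehat X_{/Z_b}$.
The locus where the extension lies in $\calP_b/K'$ is open and closed, and contains $Z_b^\diamond$.
By Lemma \ref{lem:H1} for $\mathbb{F}_\ell$, this locus is everything.
Varying $K'$, we obtain a section of $\calP_b$ over $\widehat X_{/Z_b}$.
Finally, $\widehat X_{/Z_b}\to g^{-1}(\Bun_G^b)$ is a quasicompact open immersion whose image contains all rank one points.
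So the section extends, which proves the claim.

By \eqref{eq:tubes}, $\Hom_X(g^*B,N)$ is now a product of copies of the fiber of
\[R\Gamma(\widehat X_{/Z_{\le b}},N)\to R\Gamma(\widehat X_{/Z_{<b}},N).\]
By Lemma \ref{lem:H1} this map is $R\Gamma(Z_{\le b}^\diamond,N)\to R\Gamma(Z_{<b}^\diamond,N)$.
The same computation applies to $X^\Red$ and gives the same answer.
\end{proof}

We also need to know that analytification commutes with $j_*$ in a strong sense.

\begin{lemma}\label{lem:purity}
Let $j:X'\to X$ be an open immersion of separated perfectly finitely presented $k$-schemes, and let $L$ be a local system on $X'$ with finite monodromy.
Let $T$ be a small v-stack, let $Y\to X^\diamondsuit\times T$ be \'etale, and let $Y'\subseteq Y$ be the preimage of $X'$.
For every \'etale sheaf of abelian groups $\calF$ on $Y$ we have
\[\Hom_Y(\calF,c^*j_*L\otimes M)\simeq\Hom_{Y'}(\calF,c^*L\otimes M).\]
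\end{lemma}
\begin{proof}
The functor $c^*(-)\otimes M$ has bounded amplitude and commutes with proper pushforward \cite[Proposition 27.4]{Sch}.
So we may pass to the terms of a proper hypercover.
By de Jong's theorem, we may assume that $X$ is the perfection of a smooth scheme, that $X\setminus X'$ is a strict normal crossings divisor, and that $L$ is constant.

Add the components of this divisor one at a time.
At each step, the sheaf to be pushed forward is an extension of shifted constant sheaves on smooth subschemes transverse to the next component.
This reduces us to a smooth divisor.
Working \'etale locally and absorbing a factor into $T$, we reduce to $\mathbb{G}_m\subseteq\mathbb{A}^1$.
By descent we may take $T$ affinoid perfectoid.

It now suffices to compare the cohomology of $Y$ and $Y'$ for all qcqs $Y$, since this identifies the two direct images on the \'etale site.
Let $Y_0$ be the fiber of $Y$ over $0$.
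By \cite[Proposition 11.23]{Sch}, the restriction of $Y$ to a small closed disc $\mathbb{B}$ around $0$ is $Y_0\times_T\mathbb{B}$.
By Mayer--Vietoris we may assume that $Y=Y_0\times_T\mathbb{B}$.
For every closed annulus $\mathbb{A}\subseteq\mathbb{B}$ centered at $0$, restriction gives
\[R\Gamma(Y,c^*j_*\La\otimes M)\simeq R\Gamma(Y_0\times_T\mathbb{A},M),\]
as both sides equal $R\Gamma(Y_0,M\oplus M(-1)[-1])$.
Take the limit over $\mathbb{A}$.
\end{proof}

\subsection{Shtukas with several legs.}
Let $\underline x=(x_1,\dots,x_m)$ be a sequence of legs over $S^n$.
Each $x_i$ is either a coordinate of $S^n$ or the constant leg $\pi=0$, and we write $\xi_i$ for its equation.
Let $\Sht^{\underline x}\to S^n$ classify chains of $\calI$-torsors on $\calY$
\[\calE_0\dashleftarrow\calE_1\dashleftarrow\cdots\dashleftarrow\calE_m=\varphi^*\calE_0.\]
The $i$-th modification takes place at $x_i$, and is bounded by a fixed local model or Schubert variety.
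Restriction to a neighborhood of infinity defines $\sigma:\Sht^{\underline x}\to\Bun_G$.

Let $X$ be the v-sheaf of $m$-tuples $g_i\in\calI(\mathbb{W}(R^+)[\xi_i^{-1}])$ with the same bounds, where $\mathbb{W}$ denotes $O_E$-Witt vectors.
It is a spatial kimberlite, by the proof of \cite[Theorem 7.1]{Gle26} and stability under fiber products.
Hence so is $X_d=X\times(I^{md})^\diamond$ for every $d\geq0$.
Put $\overline X_d(R,R^+)=X_d(R,R^\circ)$.

\begin{lemma}\label{lem:charts}
The map $\overline X_0\to\Sht^{\underline x}$ is a v-cover with \v{C}ech nerve $\overline X_\bullet$.
For adic $N$ we have
\[\Hom_{\Sht^{\underline x}}(\sigma^*B,N)\simeq\on{Tot}\Hom_{X_\bullet}(\sigma^*B,N),\]
and likewise over every open substack of $\Sht^{\underline x}$.
\end{lemma}
\begin{proof}
Consider a point of $\Sht^{\underline x}$ over $(R,R^+)$.
By Theorem \ref{thm:GIZ} and the one-leg case \cite[\S7]{Gle26}, its image in $\Bun_G$ is v-locally given by an element of $G(\mathbb{W}(R^\circ)[\pi^{-1}])$.
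Gluing with the trivial torsor near infinity extends the whole chain to $\calY_{[0,\infty]}$.
Over a product of points, $\calI$-torsors on this space are trivial \cite{Ans}, \cite[Theorem 2.8]{Gle21}.
Since $H^0(\calY_{[0,\infty]},\calO)=\mathbb{W}(R^\circ)$, the chain comes from $\overline X_0$.

An isomorphism between two such chains extends over infinity by \cite[Proposition 2.1.3]{PR}.
It is therefore given by an element of $\calI(\mathbb{W}(R^\circ))^m$.
This proves the first claim.

The inclusion $u:X_d\to\overline X_d$ is cut out by conditions $|a|\le1$ on Teichm\"uller coordinates.
So it is qcqs and its image contains all rank one points.
As $N$ is overconvergent we get $N\simeq u_*u^*N$, and the second claim follows.
\end{proof}

The kimberlite $X_d$ and its fiber over the closed point of $S^n$ have the same reduced locus.
Applying Theorem \ref{thm:hensel} to both gives the following.

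\begin{corollary}\label{cor:special}
For adic $N$, the complex $\Hom_{\Sht^{\underline x}}(\sigma^*B,N)$ is unchanged by restriction to the fiber over the closed point of $S^n$.
\end{corollary}

\section{The comparison with $\ell$-adic coefficients}

For an affine perfect scheme $X$, extend $F^\op\mapsto c^*F\otimes M$ to a contravariant functor $\calR_M$ from $\Shv(X)$ to v-sheaves on $X^\diamondsuit$, taking colimits to limits.
Pullback of v-sheaves preserves limits, so $\calR_M$ commutes with pullback and is defined for every prestack.
It commutes with proper pushforward, and hence with ind-proper pushforward.
On a profinite set it is $\underline{\Hom}(-,M)$, and so the same is true on $[\ast/G_b(E)]$.

For $A\in\Shv(\frakB)$ we put
\[Q(A)(B,M)=\Hom_{\Bun_G^\mer}(\sigma^*B,\gamma^*\calR_MA).\]
If $F$ is constructible on $\Sht^\sch$ with bounded support, Theorem \ref{thm:GIZ} gives
\begin{equation}\label{eq:Q}
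Q(\Nt_*F^\op)(B,M)=\Hom_{\Sht_0}(\sigma^*B,c^*F\otimes M).
\end{equation}

\begin{theorem}\label{thm:comparison}
There is an equivalence $\Phi:\Shv(\frakB)\to\calD$ such that $\langle\Phi A\rangle\simeq Q(A)$ for compact $A$.
It satisfies $j_b^*\Phi\simeq i_b^!$, $\Phi i_{b!}\simeq j_{b\sharp}$ and $\Phi i_{b*}\simeq j_{b!}$.
\end{theorem}
\begin{proof}
Restriction to $\calM_b\subseteq\Bun_G^\mer$ and the projection formula give a map
\begin{equation}\label{eq:eps}
Q(A)\to\langle j_{b\sharp}i_b^!A\rangle,
\end{equation}
natural in the compact object $A$.
Take $w$ as in Theorem \ref{thm:Zhu1}.(2) and let $j:\Sht^\sch_w\to\Sht^\sch_{\le w}$ be the open immersion.
Let $L$ be a finite-dimensional smooth representation of $I_b$, and put $\rho=\cInd_{I_b}^{G_b(E)}L^\vee$.
Then
\[i_{b!}\rho=\Nt_*(j_*L)^\op,\qquad i_{b*}\rho=\Nt_*(j_!L)^\op.\]
By Theorem \ref{thm:GIZ}, the open substack $\calU\subseteq\Sht_{0,\le w}$ lying over $\Sht_w^\sch$ is $[\widetilde{\calM}_b/I_b]$.
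For both objects, the map \eqref{eq:eps} is given by restricting \eqref{eq:Q} to $\calU$.

We first treat $i_{b!}\rho$.
The charts of Lemma \ref{lem:charts} are $(LG_{\le w}\times I^d)^\diamond$.
\'Etale locally they have the form $X^\diamond\times(\mathbb{A}^\infty)^\diamond$, where $X$ is perfectly finitely presented and both $j$ and $L$ are pulled back from $X$.
By Lemmas \ref{lem:generators} and \ref{lem:purity}, restriction to $\calU$ is an isomorphism.
Hence $Q(i_{b!}\rho)\simeq\langle j_{b\sharp}\rho\rangle$.

We next treat $i_{b*}\rho$.
Let $\calU'=\sigma^{-1}(\Bun_G^{<b})\subseteq\Sht_{0,\le w}$.
By \eqref{eq:tubes}, its preimage in each chart is the formal neighborhood of the complement of the cell of $w$.
So $\calU$ and $\calU'$ cover $\Sht_{0,\le w}$, and their intersection is $[\widetilde{\calM}^\circ_b/I_b]$.
These formal neighborhoods are spatial kimberlites \cite[Proposition 4.12]{Gle26}, and $j_!L$ vanishes on their reduced loci.
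By Theorem \ref{thm:hensel},
\[\Hom_{\calU'}(\sigma^*B,c^*j_!L\otimes M)=0.\]
The Mayer--Vietoris sequence now gives $Q(i_{b*}\rho)\simeq\langle j_{b!}\rho\rangle$.
It also shows that \eqref{eq:eps} comes from the natural map $j_{b\sharp}\rho\to j_{b!}\rho$.

The objects $i_{b*}\rho$ generate $\Shv(\frakB)^\omega$.
So $Q(A)\simeq\langle\Phi A\rangle$ for an exact functor $\Phi$ on compact objects, whose image generates $\calD^\omega$.
The map \eqref{eq:eps} becomes a map $j_{b\sharp}i_b^!A\to\Phi A$.
Its adjoint $i_b^!A\to j_b^*\Phi A$ is an isomorphism for $A=i_{b'*}\rho$, and hence for all $A$.
Therefore
\[\Hom(i_{b!}\rho,A)=\Hom(\rho,i_b^!A)\simeq\Hom(\rho,j_b^*\Phi A)=\Hom(\Phi i_{b!}\rho,\Phi A).\]
By naturality of \eqref{eq:eps}, this is the map induced by $\Phi$.
So $\Phi$ is fully faithful, hence an equivalence, on compact objects.
We extend it by colimits.
\end{proof}

\section{Monodromic central sheaves}\label{sec:central}

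From now on $G$ is unramified.
We adapt the constructions of \cite{Gai}, \cite{Bez} and \cite{ALWY} to tame monodromy.

A \emph{rigidified} torsor is an $\calI$-torsor with a trivialization of the $\sT$-torsor that it induces on $\{\pi=0\}$.
Let $\Hk_n\to S^n$ classify pairs of rigidified torsors on the completion of $\calY$ along $\{\pi=0\}+x_1+\dots+x_n$, with an isomorphism away from this divisor.
Thus $\Hk_0=(I^u\backslash LG/I^u)^\diamondsuit$.
Over $\eta^n$, the stack $\Hk_n$ is the product of $\Hk_0$ and the spherical local Hecke stack.

Sheaves on $\Hk_n$ have bounded support.
As in \cite[\S VI.6]{FS}, universal local acyclicity (ULA) over $S^n$ is tested on the corresponding Grassmannian.
We construct these sheaves modulo powers of $\ell$, after choosing lattices, and then extend scalars to $\La$.

\begin{lemma}\label{lem:unique}
Let $j$ denote a base change of $\eta^n\to S^n$.
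If $K$ is ULA over an open subset of $S^n$, then $K\simeq j_*j^*K$.
In particular, $j^*$ is fully faithful on ULA sheaves.
\end{lemma}
\begin{proof}
Over any perfectoid base, the punctured discs around $s$ are increasing unions of acyclic annuli.
Hence $j_*\Z/\ell^a=\Z/\ell^a$ on $S^n$.
If $K$ is ULA for a map $f$, then $K\otimes f^*(-)\simeq\underline{\Hom}(\mathbb{D}K,f^!(-))$, and the latter functor commutes with $j_*$.
\end{proof}

\begin{proposition}\label{prop:ULA}
For $V\in\Rep\hG^n$ and $F\in\calH^c$, the sheaf $\calS_V\boxtimes F$ extends to a ULA sheaf $K_V(F)$ on $\Hk_n$.
Its fiber $Z_V(F)$ at the closed point lies in $\calH^c$.
Moreover, $K_V(F)$ lies in the thick subcategory generated by convolutions of ULA sheaves, each supported on modifications at a single leg.
\end{proposition}
\begin{proof}
Suppose first that $n=1$ and that $F=L$ is a local system on $\sT=I/I^u$.
Put $K=j_*(\calS_V\boxtimes L)$.
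On the Grassmannian, $K$ lives on the $\sT$-torsor of rigidifications $\widetilde{\mathbb{M}}\to\mathbb{M}$, where $\mathbb{M}\to S$ is a finite union of local models.

Let $\mathbb{G}_m$ act on $\mathbb{M}$ through a regular cocharacter.
By \cite[\S5]{AGLR}, this action satisfies \cite[Hypothesis IV.6.1]{FS}.
Its fixed components are of two kinds.
There are sections $\mu(\xi)$, for cocharacters $\mu$ and $\xi=\pi-[z]$.
There are also isolated points $w$ of the special fiber, for $w$ not a translation.
The attractors and repellers lie in orbits of loop groups of unipotent radicals.
So on each of them the torsor $\widetilde{\mathbb{M}}$ is pulled back from the fixed component.

Choose a fixed component.
Twist the action on $\widetilde{\mathbb{M}}$ by a cocharacter of $\sT$, so that it is trivial over this component.
The product description just given shows that the proper space $\widetilde{\mathbb{M}}\times^{\sT}(\mathbb{P}^1)^{\dim\sT}$ again satisfies the hypothesis.
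The constituents of $L$ have finite order, so the extension by zero of $K$ is monodromic for a power of the action.
Thus \cite[\S IV.6]{FS} applies.
We obtain a hyperbolic localization $\CT(K)$ on the part of $\widetilde{\mathbb{M}}$ over the chosen component.
Its formation commutes with base change, with $j_*$ and with duality.

At an isolated point $w$ we get $\CT(K)=0$, because the generic fiber is empty.
Over $\mu(\xi)$ the torsor is $S\times\sT$.
Since $\xi\equiv-z$ modulo $\pi$, the generic fiber of $\CT(K)$ is
\begin{equation}\label{eq:CT}
\CT_\mu(\calS_V)\otimes\bigl(t\mapsto\mu(-z)^{\pm1}t\bigr)^*L
\end{equation}
(compare \cite{Fu}).
A choice of roots of $-z$ identifies the second factor with $L$.
By Lemma \ref{lem:unique}, $\CT(K)$ is then the constant family $\CT_\mu(\calS_V)\otimes L$.
In particular all hyperbolic localizations of $K$ are ULA.

Now let $A$ be a monodromic sheaf on $\Hk_0$.
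As $\lambda$ moves deep into the Weyl chamber, the spaces $\pi^\lambda I^u\pi^{-\lambda}I^u/I^u$ exhaust $LU'\cdot I^u/I^u$, for a maximal unipotent subgroup $U'$.
Only finitely many of its translates by the Iwahori--Weyl group meet the support of $A$.
So for $\lambda$ large in terms of this support, and for all $w$,
\begin{equation}\label{eq:stalk}
(A\star J_\lambda)_{w\pi^\lambda}=R\Gamma_c(w\,LU'\,I^u/I^u,A)[\on{length}(\pi^\lambda)].
\end{equation}
The same holds in families over $w\sT$.
The right side is a hyperbolic localization at $w$.
Since $J_\lambda$ is invertible, hyperbolic localizations are jointly conservative.

We can now argue as in \cite[Proposition VI.6.4]{FS}.
The sheaf $K$ is ULA if the map $p_1^*\mathbb{D}K\otimes p_2^*K\to\underline{\Hom}(p_1^*K,p_2^!K)$ is an isomorphism.
Its cone is supported on the special fiber.
The hyperbolic localizations of this map for $G\times G$ are the analogous maps for the sheaves $\CT(K)$, and these are isomorphisms.
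So the cone vanishes.
The restriction of $K_s$ to each Bruhat cell is monodromic with perfect stalks.
As $c^*$ is fully faithful, $K_s$ lies in $\calH^c$.

For the general case, note that convolution preserves monodromic ULA sheaves.
Indeed, it consists of a pushforward along a $\sT$-torsor, along which the sheaf is monodromic, and a proper pushforward.
Regard $F$ as a constant family.
Then $K_{V_1}(L_1)\star\dots\star K_{V_n}(L_n)\star F$ is a ULA extension of
\[\calS_{V_1\boxtimes\dots\boxtimes V_n}\boxtimes(L_1\star\dots\star L_n\star F).\]
The objects $L_1\star\dots\star L_n\star F$ generate $\calH^c$, so Lemma \ref{lem:unique} finishes the proof.
\end{proof}

We extend $Z_V$ to $\calH$ by colimits, where it is covariant in $V$, and we put $\calZ_V=Z_V(\mathbf 1)$.
By Lemma \ref{lem:unique}, isomorphisms between the sheaves $K_V(F)$, and identities between such isomorphisms, extend uniquely from the generic fiber.
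We obtain the following structures.

\begin{enumerate}
\item[(a)] \emph{Fusion.}
On the complement of the diagonal in $\eta\times S$ we have
\begin{equation}\label{eq:factor}
K_{V\boxtimes V'}(F)\simeq\calS_V\boxtimes K_{V'}(F).
\end{equation}
Hence $K_{V\boxtimes V'}(F)$ restricts to $K_V(Z_{V'}F)$ on $S\times s$.
It restricts to $K_{V\otimes V'}(F)$ on the diagonal.
This gives $Z_VZ_{V'}\simeq Z_{V\otimes V'}$, and three legs show associativity.
\item[(b)] \emph{Inertia.}
The action of $I_E$ on $S$ gives tensor automorphisms of $V\mapsto Z_V$.
Exchanging the two legs shows that the isomorphism $Z_VZ_{V'}\simeq Z_{V'}Z_V$ induced by $V\otimes V'\simeq V'\otimes V$ respects the action of $I_E$ on the factor $Z_V$.
\item[(c)] \emph{Centrality.}
We have $K_V(F)\star F'\simeq K_V(F\star F')\simeq F\star K_V(F')$.
Thus $Z_V=\calZ_V\star(-)$, and $V\mapsto\calZ_V$ is a monoidal functor to the Drinfeld center of the homotopy category of $\calH$.
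Inertia acts by automorphisms of central objects.
\item[(d)] \emph{Frobenius.}
Suppose that $V\in\Rep{}^LG$, where ${}^LG$ is formed with an unramified splitting field.
The descent of $\calS_V$ to $\mathrm{Div}^1$ and the choice of a Frobenius lift give $\phi K_V(F)\simeq K_V(\phi F)$.
Hence $\phi\calZ_V\simeq\calZ_V$ as central objects.
\end{enumerate}

\begin{proposition}\label{prop:wakimoto}
The object $\calZ_V$ has a finite $I_E$-equivariant filtration with graded pieces $V(\mu)\otimes J_{\pm\mu}$, where $V(\mu)$ runs over the weight spaces of $V$.
Wild inertia acts trivially on each piece, and $\tau$ acts by the monodromy operator $e^{\pm\mu}\in\calO(\hT)$.
\end{proposition}
\begin{proof}
The unit $\mathbf 1$ is a colimit of local systems $L$ on $\sT$, and the supports of the $Z_V(L)$ are uniformly bounded.
So one $\lambda$ works in \eqref{eq:stalk} for all $L$.
By the computation of $\CT(K)$, the sheaf $Z_V(L)\star J_\lambda$ is nonzero only on the cells of the elements $\pi^{\lambda+\mu}$.
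There it is given by \eqref{eq:CT}.
By geometric Satake, $\CT_\mu(\calS_V)$ is dual to a weight space, placed in degree $\on{length}(\pi^\lambda)-\on{length}(\pi^{\lambda+\mu})$.

Now filter by cells, pass to the colimit over $L$, and convolve with $J_{-\lambda}$.
Inertia acts trivially on $\CT_\mu(\calS_V)$, and it acts on the roots of $-z$ through the tame character.
This gives the stated action.
\end{proof}

\section{Hecke operators are convolution with central sheaves}

Put $\sC=\Phi\circ\Ch:\calH\to\calD$.

\begin{theorem}\label{thm:hecke}
There are isomorphisms $\theta_{V,F}:T_V\sC(F)\to\sC(Z_VF)$, natural in $V\in\Rep\hG$ and in $F\in\calH$, with the following properties.
\begin{enumerate}
\item They are $I_E$-equivariant, $\theta_{1,F}$ is the identity, and
\[\theta_{V\otimes V',F}=\theta_{V,Z_{V'}F}\circ T_V(\theta_{V',F}).\]
\item They carry $T_V(\rot_{F,F'})$ to $\rot_{F,Z_VF'}$.
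\item There is $\omega\in W_E$ of degree $\pm1$ such that, for $V\in\Rep{}^LG$, they carry $\omega\circ T_V(\rot_{F,F'})$ to $\rot_{Z_VF,F'}$.
\end{enumerate}
In (2) and (3) we use the identifications (c) and (d) of \S\ref{sec:central}.
\end{theorem}
\begin{proof}
All maps and homotopies below are functorial in $F,F'\in\calH^c$, so they extend to $\calH$ by colimits.

Let $\Sht_n\to S^n$ be the stack of $\calI$-shtukas with legs at $\pi=0$ and at $x_1,\dots,x_n$.
For $K$ on $\Hk_n$, define $[K]$ on $\Sht_n$ by pulling back to the $\sT$-torsor of rigidifications and taking the $!$-pushforward.
For $T\to S^n$ put
\[Q_T(K)(B,M)=\Hom_{\Sht_n\times_{S^n}T}(\sigma^*B,[K]\otimes M).\]

\emph{The special fiber.}
If $K$ is a convolution of one-leg ULA sheaves, then $[K]$ is the proper pushforward of an adic sheaf on some $\Sht^{\underline x}$.
By Proposition \ref{prop:ULA}, Corollary \ref{cor:special} and \eqref{eq:Q}, restriction to the closed point gives
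\begin{equation}\label{eq:special}
Q_{S^n}(K_V(F))\simeq\langle\sC(Z_VF)\rangle.
\end{equation}

\emph{The generic fiber.}
Near $\pi=0$, a shtuka over $\eta$ has only one leg.
Frobenius extends this germ uniquely to a point of $\Sht_0$.
The two shtukas differ by a modification along the forward Frobenius translates of $x_1$, and this is the same as a modification of the associated bundles on the curve.
Hence
\begin{equation}\label{eq:product}
\Sht_1\times_S\eta\simeq\Sht_0\times_{\sigma,\Bun_G,h_1}\Hck.
\end{equation}
Under this isomorphism $\sigma$ becomes $h_2$, and $[K_V(F)]$ becomes $\calS_V\otimes h_1^*[F]$.

For adic $N$ we have $\calS_V\otimes N\simeq\underline{\Hom}(\calS_V^\vee,N)$.
Indeed, $\calS_V$ is v-locally built from sheaves $i_*\La$ for closed immersions $i$, and $(i_*\La)^\vee=i_\natural\La$ \cite[\S VII.4]{FS}.
Let $T_V^t$ be the Hecke operator with $h_1$ and $h_2$ exchanged.
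Adjunction, the acyclicity of $\eta$ and the projection formula give
\begin{equation}\label{eq:generic}
Q_\eta(K_V(F))(B,M)\simeq\langle\sC(F)\rangle(T_V^tB,M)\simeq\langle T_V\sC(F)\rangle(B,M).
\end{equation}

Over $\eta^2$ the same construction gives a map from $\Sht_2$ to the analogue of \eqref{eq:product} with two legs.
It is an isomorphism away from the divisors $x_1=\varphi^i(x_2)$ with $i\neq0$.
Near these divisors it is a convolution morphism.
By fusion it pushes $\calS_{V\boxtimes V'}$ forward to $\calS_{V\boxtimes V'}$, as in the proof of \cite[Proposition IX.3.2]{FS}.
So \eqref{eq:generic} also holds over $\eta^2$, compatibly with restriction to the diagonal.

\emph{Definition of $\theta$.}
By \eqref{eq:special} and \eqref{eq:generic}, restriction from $S$ to $\eta$ is a map $\langle\sC(Z_VF)\rangle\to\langle T_V\sC(F)\rangle$.
We let $\theta_{V,F}$ be the corresponding morphism.
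It is natural and $I_E$-equivariant, and it is the identity for $V=1$.

\emph{Tensor products.}
Let $K=K_{V\boxtimes V'}(F)$.
Let $\Omega\subseteq\eta\times S$ be the open locus where $|z_2|\le|z_1|^a$ for some $a>1$.
The projection $\Omega\to S$ is acyclic, being v-locally an increasing union of families of annuli.
Over $\Omega$ the leg $x_2$ is closer to $\pi=0$ than $x_1$ is.
So the argument for \eqref{eq:product} identifies $\Sht_2$ over $\Omega$ with $\Sht_1\times_{\Bun_G}\Hck$ over $\Omega$.
Using \eqref{eq:factor} we get
\[Q_\Omega(K)(B,M)\simeq Q_S(K_{V'}(F))(T_V^tB,M),\]
compatibly with restriction to $s$ and to $\eta$ in the second coordinate.
In particular $Q_\Omega(K)\simeq Q_{\eta\times s}(K)\simeq\langle T_V\sC(Z_{V'}F)\rangle$.

Consider the commutative square of restriction maps
\[\begin{array}{ccc}
Q_{S^2}(K)&\longrightarrow&Q_\Omega(K)\\
\big\downarrow&&\big\downarrow\\
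Q_{\eta^2}(K)&\longrightarrow&Q_{\Omega\cap\eta^2}(K).
\end{array}\]
The top map corresponds to $\theta_{V,Z_{V'}F}$, as we see by restricting to $S\times s$.
The right map corresponds to $T_V(\theta_{V',F})$.
The left map corresponds to $\theta_{V\otimes V',F}$, as we see by restricting to the diagonal.
The bottom map is the fusion isomorphism $T_VT_{V'}\simeq T_{V\boxtimes V'}$.
This proves (1).

\emph{Invertibility.}
By (1), naturality in $V$ and the triangle identities, the composite
\[\sC(Z_VF)\xrightarrow{\mathrm{coev}}T_VT_{V^*}\sC(Z_VF)\xrightarrow{T_V\theta}T_V\sC(Z_{V^*}Z_VF)\xrightarrow{\mathrm{ev}}T_V\sC(F)\]
is inverse to $\theta_{V,F}$.

\emph{Rotation.}
We may compute $Q_T(K\star K')$ on the stack of two-step chains.
The partial Frobenius
\[(\calE_0\dashleftarrow\calE_1\dashleftarrow\varphi^*\calE_0)\mapsto(\calE_1\dashleftarrow\varphi^*\calE_0\dashleftarrow\varphi^*\calE_1)\]
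is an isomorphism that commutes with $\sigma$.
Over $s$ it induces $\rot$.

For $(K,K')=(F,K_V(F'))$ it fixes the moving leg.
Under \eqref{eq:product} it is the partial Frobenius of the first factor times the identity of $\Hck$.
This proves (2).

For $(K,K')=(K_V(F),F')$ it replaces the moving leg by its Frobenius translate.
It thus covers the automorphism of $S$ given by a Frobenius element of $W_E$, which acts on $\eta$ over $\mathrm{Div}^1=\eta/W_E$.
Under \eqref{eq:product} it is the partial Frobenius of the first factor times the action of this element on $\Hck$.
That action defines the Weil action on $T_V$, which proves (3).
\end{proof}

\section{Rigidity of the central functor}\label{sec:rigid}

Fix $\zeta$.
We regard $\Coh(\St)$ as a subcategory of $\calH_\zeta$ by Theorem \ref{thm:Zhu2}, and we write $\calZ_V$ for its $\zeta$-component.
In this section \emph{generically} means after tensoring with the fraction field of $R_0$.
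Generically, $\mathsf p$ is a $W$-torsor, and each component of $\mathsf Y$ is the classifying stack of $\hT$ over a field.

Recall that $\calA=\mathsf p_*\calO_{\mathsf Y}$ is a vector bundle of rank $|W|$.
The normalized trace gives a projector $e$ from $\calA$ onto $\calO_{\mathsf X}$.
It follows that a map between bundles pulled back from $\mathsf X$, to $\mathsf Y$ or to $\St$, descends to $\mathsf X$ as soon as it does so generically.
For $\calE\in\Vect(\mathsf X)$ we write $\Xi(\calE)$ for its pullback to $\St$, and we put $\Xi=\Xi(\calO)$.

Let $m_V$ be the action of $\tau^{\pm1}$ on $\calZ_V$.
We choose the sign so that $m_V$ acts by $e^\mu$ on the piece of Proposition \ref{prop:wakimoto} attached to $V(\mu)$.

\subsection{Descent to the adjoint quotient.}
\begin{proposition}\label{prop:descent}
There is a monoidal functor $V\mapsto\calQ_V$ from $\Rep\hG$ to $\Vect(\mathsf X)$ such that $\calZ_V\simeq\Delta_*\mathsf p^*\calQ_V$.
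The maps $m_V$, the isomorphisms $\phi\calZ_V\simeq\calZ_V$, and the centrality isomorphisms
\[\Xi(\calQ_V\otimes\calE)=\calZ_V\star\Xi(\calE)\simeq\Xi(\calE)\star\calZ_V=\Xi(\calE\otimes\calQ_V)\]
all descend to $\mathsf X$.
The last one is the identity for $\calE=\calO$.
Wild inertia acts trivially on $\calZ_V$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:wakimoto}, $\calZ_V$ is a coherent sheaf on $\St$ filtered by line bundles on the diagonal.
It is $R_0$-torsion free, and generically the diagonal is open and closed.
So it is killed by the ideal of the diagonal, and $\calZ_V=\Delta_*\calP_V$ for a vector bundle $\calP_V$ on $\mathsf Y$.
Generically the filtration splits uniquely, so an endomorphism of $\calP_V$ is determined by its effect on the graded pieces.
This proves the claim about wild inertia.

Generically, $\Vect(\St)$ is the category of bimodules over the separable algebra $\calA$ in $\Vect(\mathsf X)$.
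By Morita invariance these two monoidal categories have the same Drinfeld center.
So generically the central object $\calZ_V$, which is supported on the diagonal, comes from a central object $\calQ_V$ of $\Vect(\mathsf X)$, and all the assertions hold.
The descent datum is the centrality isomorphism $d:\mathrm{pr}_1^*\calP_V\simeq\mathrm{pr}_2^*\calP_V$ for $\Xi$.

Now $d$ is an isomorphism on all of $\St$.
By base change it gives
\[\mathsf p^*\mathsf p_*\calP_V\simeq\calP_V\otimes\mathsf p^*\calA.\]
As $\mathsf p$ is surjective, $\mathsf p_*\calP_V$ is a vector bundle.
The projector $1\otimes e$ descends generically, so it descends.
Its image is a bundle $\calQ_V$ with $\mathsf p^*\calQ_V\simeq\calP_V$.
The remaining maps descend because they do so generically.
\end{proof}

\subsection{The endofunctor $\bfQ$.}
Let $g_U$ denote the tautological automorphism of the bundle $U\otimes\calO$ on $\hG/\hG$, for $U\in\Rep\hG$.
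By the Peter--Weyl theorem, every map $V\otimes\calO\to V'\otimes\calO$ is uniquely a sum over irreducible $U$ of composites
\begin{equation}\label{eq:PW}
V\xrightarrow{\mathrm{coev}}U\otimes U^*\otimes V\xrightarrow{g_U\otimes1}U\otimes U^*\otimes V\xrightarrow{h}V',
\end{equation}
with $h$ a map of representations.
Apply $\calQ$ to the outer maps and replace $g_U$ by $m_U$.
By (b) of \S\ref{sec:central}, this rule respects composition and tensor products (compare \cite[Proposition 4]{AB}).
We obtain a monoidal functor $\bfQ$ with $\bfQ(V\otimes\calO)=\calQ_V$ and $\bfQ(g_V)=m_V$.

\begin{proposition}\label{prop:rigid}
The functor $\bfQ$ is linear over $\calO(\hT\git W)$.
Its $R_0$-linear extension $\bfQ:\Vect(\mathsf X)\to\Vect(\mathsf X)$ is an equivalence.
Every vector bundle on $\mathsf X$ is a summand of a bundle $\calE$ with $\bfQ\calE\simeq\calE$.
\end{proposition}
\begin{proof}
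\emph{Linearity.}
Let $t\in\hT$ be the image of a geometric generic point of $\mathsf Y$.
The map $\bfQ:\calO(\hT\git W)\to R_0$ gives a second geometric point of $\hT\git W$, which we lift to $t'\in\hT$.
Apply $\bfQ$ to the Cayley--Hamilton identity for $g_V$.
It shows that the eigenvalues $\mu(t)$ of $m_V$ lie among the $\mu(t')$, where $\mu$ runs over the weights of $V$.
The $\mu(t)$ are pairwise distinct, so the two sets are equal.
By induction on the highest weight, all Weyl orbit sums agree at $t$ and $t'$.
This proves linearity.

Every bundle on $\mathsf X$ is a summand of some $V\otimes\calO$, so $\bfQ$ extends to $\Vect(\mathsf X)$.
Over a geometric generic point, the simple objects $\calO(\mu)$ are the eigenspaces of the $g_V$.
By Proposition \ref{prop:wakimoto}, $\bfQ$ sends $\calO(\mu)$ to $\calO(\pm\mu)$.
Hence $\bfQ$ is generically fully faithful, and it preserves weights up to sign.

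\emph{Full faithfulness.}
By duality it suffices to show that $\Gamma(\mathsf X,\calE)\to\Gamma(\mathsf X,\bfQ\calE)$ is bijective.
Both modules are reflexive, so we may localize at a height one prime $\mathfrak p\subseteq R_0$.
Let $u$ be a uniformizer of $R_{0,\mathfrak p}$, and let $A=\calO(\hG)\otimes_{\calO(\hT\git W)}R_{0,\mathfrak p}$.
This is a regular domain.
The fibers of $\hG\to\hT\git W$ are geometrically irreducible.
So $(u)=\mathfrak d^n$ for an invertible prime ideal $\mathfrak d$ and some $n\geq1$.
Let $v$ be the order of vanishing along $\mathfrak d$.
We must show that $v(\bfQ x)=v(x)$ for every section $x$ of a vector bundle.

Let $\mathfrak a(x)\subseteq A$ be the ideal generated by the coordinates of $x$.
Every $\hG$-stable ideal arises in this way.
If $\mathfrak a(x)\subseteq\mathfrak a(x')$, then $x$ is the image of $x'$ under a map of bundles, because $\hG$ is linearly reductive.
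So
\[v'(\mathfrak a(x)):=v(\bfQ x)\]
is a well-defined, order-reversing function on nonzero stable ideals, with values in $\Z_{\ge0}$.
It takes sums to minima.
It takes products to sums, since $\bfQ$ is monoidal.
By linearity $v'(u)=n$.

Let $P$ be the largest stable ideal with $v'(P)>0$.
It is prime among stable ideals, and hence prime because $\hG$ is connected.
It contains $u$, and hence $\mathfrak d$.

Suppose that $P\neq\mathfrak d$.
Then the geometric fiber over $\mathfrak p$ has more than one orbit, so its semisimple elements are not regular.
As $\mathfrak p$ has height one, such an element is a generic point of a component of the kernel of a root.
Its stabilizer in $W$ is generated by the corresponding reflection.
Its centralizer is therefore connected of semisimple rank one.
By Luna's slice theorem, $\hG\to\hT\git W$ is smoothly equivalent near this element to $\det:\mathfrak{sl}_2\to\mathbb{A}^1$ near $0$.
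Thus $n=1$, the ideal $P$ defines the closed orbit, and $u\in P^2A_P$.
The stable ideal $\mathfrak b=(P^2:u)$ is then not contained in $P$, so $v'(\mathfrak b)=0$.
We get
\[1=v'(u\mathfrak b)\geq2v'(P)\geq2,\]
which is absurd.

So $P=\mathfrak d$, and $v'(\mathfrak d)=1$.
Every nonzero stable ideal has the form $\mathfrak d^a\mathfrak b$ with $\mathfrak b\not\subseteq\mathfrak d$.
Hence $v'=v$, as required.

\emph{Essential surjectivity.}
Since $R_0$ is complete, a bundle on $\mathsf X$ is determined by its fiber at the closed point.
This fiber is a representation of a reductive group with maximal torus $\hT$.
So there are only finitely many indecomposable bundles whose weights lie in a given finite set stable under $W$ and $-1$.
The fully faithful functor $\bfQ$ maps this finite collection injectively to itself, and therefore permutes it.
This proves the remaining claims.
\end{proof}

\section{The conjecture in depth zero.}

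Choose a pinning such that $\psi$ has generic depth zero at the associated hyperspecial vertex $x$.
Then $\psi$ induces a generic character $\psi_1$ of $I^u(\mathbb{F}_q)$.
The following lemma is known (see \cite{GG} for a description of the whole depth filtration).
We include a short proof.

\begin{lemma}\label{lem:IW}
The depth-zero summand of $\cInd_{U(E)}^{G(E)}\psi$ is $\cInd_{I^u(\mathbb{F}_q)}^{G(E)}\psi_1$.
\end{lemma}
\begin{proof}
By duality it suffices to show that $\rho^{I^u(\mathbb{F}_q),\psi_1}\to\rho_{U(E),\psi}$ is bijective for every representation $\rho$ of depth zero.
For a facet $\mathfrak f$ of the reduced building, let $G_{\mathfrak f}$ be its parahoric subgroup and $G_{\mathfrak f}^+$ the pro-$p$ radical.
The chain complex of $\mathfrak f\mapsto\rho^{G_{\mathfrak f}^+}$ resolves $\rho$ \cite{MS}.
The standard apartment is a fundamental domain for $U(E)$.
Taking $(U(E),\psi)$-coinvariants therefore gives a resolution of $\rho_{U(E),\psi}$ indexed by the facets of the apartment.

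The term of $\mathfrak f$ vanishes unless $\mathfrak f$ lies in the closed antidominant cone with vertex $x$.
In that case, let $\mathfrak c$ be the alcove reached from $\mathfrak f$ by moving slightly in a regular dominant direction.
Then $G_{\mathfrak f}^+\cdot(U(E)\cap G_{\mathfrak f})=G_{\mathfrak c}^+$.
The term of $\mathfrak f$ is the isotypic space for a character of $G_{\mathfrak c}^+$ that depends only on $\mathfrak c$.

Filter the complex according to $\mathfrak c$.
Call a wall of $\mathfrak c$ \emph{lower} if its simple affine root has positive gradient.
Let $J$ be the set of simple roots that are positive on $\mathfrak c$, which we identify with their walls through $x$.
The facets belonging to $\mathfrak c$, if there are any, are cut out by the sets of lower walls that contain $J$.
So the graded piece is acyclic unless every lower wall is in $J$.
In that case, the positive relations among the gradients of the walls show that they all lie in the span of $J$.
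Then $J$ contains every simple root and $\mathfrak f=x$.
The term of $x$ is $\rho^{I^u(\mathbb{F}_q),\psi_1}$.
\end{proof}

\begin{theorem}\label{thm:main}
The category $\calD^0$ is stable under the spectral action.
The functor $c_\psi$ restricts to a $\Perf(\Par)$-linear equivalence $\calD^{0,\omega}\simeq\Coh(\Par^\tame)$, which takes $\calW_\psi^0$ to $\calO$.
Moreover, $\mathbb{L}\Phi^{-1}\simeq\alpha\circ c_\psi$ on $\calD^{0,\omega}$, for a $t$-exact autoequivalence $\alpha$.
\end{theorem}
\begin{proof}
By Theorems \ref{thm:Zhu2} and \ref{thm:comparison}, the functor $\mathbb{L}\Phi^{-1}$ identifies $\calD^0$ with the sum of the categories $\IndCoh(\Par_\zeta)$.
We suppress this identification from the notation.
By Lemma \ref{lem:IW}, the $\zeta$-component $\calW_\zeta$ of $\calW_\psi^0$ is $\calO_{\Par_\zeta}$.

The $\zeta$-summand is generated by $\sC(\calH_\zeta)$.
By Theorem \ref{thm:hecke} it is stable under Hecke operators, and hence under the spectral action.
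We study the functor
\[\alpha:\Perf(\Par)\to\Coh(\Par_\zeta),\qquad P\mapsto P*\calW_\zeta.\]

\emph{Step 1: Hecke operators on the bundles $r^*\calE$.}
For $\calE\in\Vect(\mathsf X)$ we have $\sC(\Xi(\calE))=r^*(\calE\otimes\calA)$.
By Theorem \ref{thm:Zhu2}.(3), the projector $1\otimes e$ on this object is the composite
\[\sC(\Xi(\calE))\to\sC(\Xi\star\Xi(\calE))\xrightarrow{\rot}\sC(\Xi(\calE)\star\Xi)\to\sC(\Xi(\calE)).\]
Here the outer maps come from the unit and the normalized trace of $\calA$.
Indeed, the first map views a function of $y_0$ as a function of $(y_0,y_1)$, and after rotation the last map averages over $y_0$.

By Proposition \ref{prop:descent}, the functor $Z_V$ takes these outer maps to the analogous maps for $\calQ_V\otimes\calE$.
By Theorem \ref{thm:hecke}.(2), $\theta$ therefore commutes with the projectors.
It induces isomorphisms
\[\vartheta_{V,\calE}:T_V(r^*\calE)\simeq r^*(\calQ_V\otimes\calE).\]
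These are natural in $V$ and $\calE$, compatible with tensor products in $V$, and $I_E$-equivariant.

\emph{Step 2: inertia.}
Taking $\calE=\calO$, we see that $\alpha(V\otimes\calO)\simeq r^*\calQ_V$ is a vector bundle.
Wild inertia acts trivially on it, so $\alpha$ factors through $\Perf(\Par^\tame)$.
On the source of $\alpha$, take the value at $\tau^{\pm1}$ as the coordinate $g$, with the sign of \S\ref{sec:rigid}.
By Step 1, $\alpha$ takes the map \eqref{eq:PW} to the pullback of its image under $\bfQ$.
Since $\bfQ$ is linear over $\calO(\hT\git W)$, the functor $\alpha$ factors through $\Perf(\Par_\zeta)$, and
\begin{equation}\label{eq:alphaQ}
\alpha\circ r^*\simeq r^*\circ\bfQ\qquad\text{on }\Vect(\mathsf X).
\end{equation}
Every bundle on $\Par_\zeta$ is a summand of some $r^*\calE$.
So $\alpha$ restricts to an endofunctor of $\Vect(\Par_\zeta)$.

\emph{Step 3: this endofunctor is full.}
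By \eqref{eq:alphaQ} and Proposition \ref{prop:rigid}, its image contains every map pulled back from $\mathsf X$.
For $\calE\in\Vect(\mathsf X)$, let $f_\calE:r^*\calE\simeq r^*\phi\calE$ be the tautological isomorphism.

Let $V\in\Rep{}^LG$ and $V'\in\Rep\hG$.
Apply Theorem \ref{thm:hecke}.(3) with $F=\mathbf 1$ and $F'=\Xi(\calQ_{V'})$.
By Theorem \ref{thm:Zhu2}.(3), the map $\rot_{\calZ_V,F'}$ is $f_{\calQ_V}\otimes1$, up to the order of the tensor factors.
It is followed by the Frobenius and centrality isomorphisms, and these descend to $\mathsf X$ by Proposition \ref{prop:descent}.
So the action of $\omega$ on $T_V(r^*\calQ_{V'})$ is $r^*h\circ(f_{\calQ_V}\otimes1)$, for an isomorphism $h$ of bundles on $\mathsf X$.
This action is the image under $\alpha$ of an automorphism of $V\otimes V'\otimes\calO$.
Hence $f_{\calQ_V}\otimes1$ lies in the image of $\alpha$.

By Proposition \ref{prop:rigid}, every bundle on $\mathsf X$ is a summand of some $\calQ_V$ with $V\in\Rep{}^LG$.
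Therefore all maps $f_\calE\otimes1_{r^*\calE'}$ lie in the image.
Now the coordinate ring of the scheme of pairs $(g,f)$ is spanned, over the functions of $g$, by the matrix coefficients of $f^{\pm1}$.
As in \eqref{eq:PW}, every map between bundles pulled back from $\mathsf X$ is thus a composite of one map $f_\calE\otimes1$ and two maps pulled back from $\mathsf X$.
This proves fullness.

\emph{Step 4: it is faithful.}
Let $\calE\in\Vect(\mathsf X)$ satisfy $\bfQ\calE\simeq\calE$.
By \eqref{eq:alphaQ} and Step 3, $\alpha$ induces a surjective endomorphism of the ring $\End(r^*\calE)$.
This ring is finite over a finitely generated commutative $\La$-algebra, and so it is noetherian.
A surjective endomorphism of a noetherian ring is injective.
By Proposition \ref{prop:rigid}, every bundle on $\Par_\zeta$ is a summand of such an $r^*\calE$.
So $\alpha$ is faithful.
It is then essentially surjective as well, since idempotents split.

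\emph{Step 5: conclusion.}
The stack $\Par_\zeta$ is the quotient of an affine scheme by a reductive group in characteristic zero.
Its vector bundles therefore have no higher extensions, and they generate the connective part of $\QCoh(\Par_\zeta)$.
Hence $\alpha$ is an autoequivalence of $\Perf(\Par_\zeta)$, and it extends to a $t$-exact autoequivalence of $\QCoh(\Par_\zeta)$.
This extension and its inverse preserve $\Coh(\Par_\zeta)$, because the coherent sheaves are the quotients of vector bundles.

Let $A\in\calD^{0,\omega}$ lie in the $\zeta$-summand and let $P\in\Perf(\Par)$.
Then $P^\vee*A$ lies in the same summand, so
\begin{align*}
\Hom(P,c_\psi A)&=\Hom(\calW_\psi,P^\vee*A)=\Hom(\calW_\zeta,P^\vee*A)\\
&=\Hom(\alpha P,A)=\Hom(P,\alpha^{-1}A).
\end{align*}
Thus $c_\psi\simeq\alpha^{-1}\mathbb{L}\Phi^{-1}$ on $\calD^{0,\omega}$.
This is an equivalence onto $\Coh(\Par^\tame)$, and it takes $\calW_\psi^0$ to $\calO$.
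Finally, $c_\psi$ is $\Perf(\Par)$-linear, being the right adjoint of a linear functor over a rigid monoidal category.
\end{proof}

\end{document}
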